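\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\Gamma}
\newcommand{\ep}{\epsilon}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}
\title{Equidistribution of unipotent orbits along Cantor sets}
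\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected Lie group, $\G<G$ a lattice and $\{u_t\}$ a unipotent one-parameter subgroup. By the work of Ratner, every orbit of $\{u_t\}$ in $G/\G$ is equidistributed in its closure. We prove that this remains true, for every orbit, when time is distributed according to the dilates of a self-similar measure, or is restricted to the integers with missing digits, unless it already fails on a torus factor of the orbit closure. No assumption is made on the lattice, the starting point or the dimension of the Cantor set.
\end{abstract}

\maketitle

\section{Introduction}

Ratner's equidistribution theorem of 1991 determines the distribution of {\it every} orbit of a unipotent flow on a homogeneous space of finite volume \cite{Ra2}. Little is known when the orbit is observed only on a thin set of times. The available results mostly concern horospherical flows and depend on a spectral gap; see \cite{Ve,FKR} for thin sets of arithmetic origin and \cite{KL,DJ,BHZ1} for fractal sets. In this article we extend Ratner's theorem to self-similar sets of times, for all unipotent flows on all homogeneous spaces of finite volume.

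\medskip

Let $G$ be a connected Lie group with Lie algebra $\fg$, let $\G<G$ be a lattice, and let $m_X$ be the invariant probability measure on
$$X:=G/\G.$$
A one-parameter subgroup $U=\{u_t=\exp t\xi\}$ is {\it unipotent} if $\ad\xi$ is nilpotent. Ratner's theorem says that for each $x\in X$ there is a closed connected subgroup $H\supset U$ such that $\overline{Ux}=Hx$ carries an $H$-invariant, $U$-ergodic probability measure $m_x$, and $\int_0^1\delta_{u_{Tt}x}\,dt\to m_x$ as $T\to\infty$.

A probability measure $\nu$ on $\R$ is {\it self-similar} if
\be\label{ss}
\nu=\sum_{a\in\cA}p_a\,(f_a)_*\nu ,
\ee
where $\cA$ is finite, $p_a>0$, and the $f_a$ are affine maps with slopes $r_a$, $0<|r_a|<1$, and without a common fixed point. We impose no separation condition. For $G=\SL_2(\R)$, there is the following fractal version of Ratner's theorem. Here $u_t$ is the upper triangular unipotent group and $a_T={\rm diag}(T^{1/2},T^{-1/2})$.

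\begin{thm}[\cite{BHZ1}, B\'enard-He-Zhang]\label{bhz}
Let $G=\SL_2(\R)$ and let $\nu$ be self-similar. There is $c>0$ such that for all $x\in X$, $T>1$ and $\psi\in C_c^\infty(X)$,
$$\int\psi(a_Tu_tx)\,d\nu(t)=m_X(\psi)+O\big({\rm inj}(x)^{-1}\|\psi\|_{C^1}T^{-c}\big).$$
\end{thm}

As $u_{Tt}x=a_Tu_ta_T^{-1}x$, this shows that $\int\delta_{u_{Tt}x}\,d\nu(t)\to m_X$ if $X$ is compact or if $x$ satisfies a Diophantine condition. Analogues of Theorem \ref{bhz} have been obtained for fractal measures which span a horospherical subgroup $\R^d<\SL_{d+1}(\R)$ (\cite{KLW,BHZ2,AG,Zh,Shao}). To our knowledge, the question whether Lebesgue measure may be replaced by $\nu$ in Ratner's theorem has remained open for general unipotent flows, already for the middle-thirds Cantor measure and $G=\SL_3(\R)$.

We answer this question completely. There is one obstruction: dilates of the Cantor measure are not equidistributed on the circle. To isolate it, let $G^\flat$ be the identity component of the closure of $[G,G]\G$. It is a normal subgroup containing $[G,G]$, the group $G^\flat\G$ is closed, and
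$$\T(X):=G/G^\flat\G$$
is a torus. The fibers of $X\to\T(X)$ are the $G^\flat$-orbits. If $G$ is semisimple, or more generally perfect, then $\T(X)$ is a point. Since $\overline{Ux}$ is a quotient of $H$ by a lattice, the torus $\T(\overline{Ux})$ is defined as well.

In the next two theorems, which are our main results, $U$ is any unipotent one-parameter subgroup and $x$ is any point of $X$.

\begin{thm}\label{frac}
Let $\nu$ be a self-similar measure on $\R$. Then
$$\lim_{T\to\infty}\int\psi(u_{Tt}x)\,d\nu(t)=m_x(\psi)\quad\text{for all }\psi\in C_b(X)$$
if and only if at least one of the following holds:
\begin{enumerate}
\item $\T(\overline{Ux})$ is a point;
\item the Fourier transform of $\nu$ vanishes at infinity.
\end{enumerate}
More precisely, convergence holds along a sequence $T_n\to\infty$ if and only if it holds along $T_n$ for the characters of $\T(\overline{Ux})$.
\end{thm}

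Condition (2) holds, for instance, if the $r_a$ are positive and some ratio $\log r_a/\log r_{a'}$ is irrational \cite{LS}.

Now fix an integer $q\ge2$ and a set $D\subset\{0,\dots,q-1\}$ with $|D|\ge 2$. Let $\cK$ be the set of positive integers all of whose digits in base $q$ belong to $D$, and put $\cK(N)=\cK\cap[1,N]$. By the discrete time form of Ratner's theorem \cite{Ra2}, the sequence $(u_nx)_{n\ge1}$ is equidistributed with respect to a homogeneous probability measure $m_Y$ with support $Y:=\overline{\{u_nx:n\in\Z\}}$. Let $k$ be the number of connected components of $Y$.

\begin{thm}\label{digits}
We have
$$\lim_{N\to\infty}\frac1{|\cK(N)|}\sum_{n\in\cK(N)}\psi(u_nx)=m_Y(\psi)\quad\text{for all }\psi\in C_b(X)$$
if and only if $\cK$ is equidistributed modulo $k$. In particular, this holds whenever $Y$ is connected.
\end{thm}

Thus, for $G$ semisimple, every dense unipotent orbit is equidistributed along the integers with digits $0$ and $1$ in base $q$. This set has about $N^{\log 2/\log q}$ elements below $N$, and the exponent is arbitrarily small. Equidistribution along such sets was known for polynomials modulo one \cite{BFLMR}, and it is studied on nilmanifolds, in the setting of IP sets, in \cite{KS,HS}. Convergence almost everywhere in general measure preserving systems is the subject of \cite{BIK}.

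We deduce both theorems from a uniform statement, in which the flow and the starting point may vary. A smooth map $\phi:\R\to G$ is a {\it polynomial curve of degree at most $d$} if $\Ad\phi(t)$ and $\partial\phi(t):=\phi'(t)\phi(t)^{-1}\in\fg$ are polynomials in $t$ of degree at most $d$.

\begin{thm}\label{main}
Let $\phi_n$ be polynomial curves of bounded degree. Suppose that
\begin{itemize}
\item[(a)] for some $T_n\to\infty$, the polynomials $T_n^{-1}\partial\phi_n$ converge to a polynomial $\xi:\R\to\fg$;
\item[(b)] for some $s_n\to s_*$ in $\R$, the points $\phi_n(s_n)\G$ converge to a point $x_*$ whose orbit under $\exp\R\xi(s_*)$ is dense in $X$.
\end{itemize}
Then for every self-similar measure $\nu$, the measures $\int\delta_{\phi_n(t)\G}\,d\nu(t)$ form a tight sequence, and all of its limits are $G^\flat$-invariant.
\end{thm}

\begin{cor}\label{transfer}
Let $G$ be simple and non-compact with finite center, and let $\phi_n$ be polynomial curves of bounded degree. If $\frac1{|J|}\int_J\delta_{\phi_n(t)\G}\,dt\to m_X$ for every open interval $J\subset[0,1]$, then $\int\delta_{\phi_n(t)\G}\,d\nu(t)\to m_X$ for every self-similar measure $\nu$.
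\end{cor}

This applies, for example, to the expanding translates of non-degenerate polynomial curves considered by Shah \cite{Sh}.

Unlike Theorem \ref{bhz}, our results give no rate of convergence. We also remark that Theorem \ref{frac} fails for non-linear Cantor sets. Let $x\in\SL_2(\R)/\SL_2(\Z)$ satisfy $a_Sx=x$ with $S>1$; then $Ux$ is dense. The points $u_{S^nt}x=a_S^nu_tx$ nevertheless stay in a fixed compact set when $t$ ranges over a suitable M\"obius image of a Cantor set of numbers with bounded partial quotients.

\medskip

Our strategy comes from the work of Mohammadi and Oh \cite{MO1} on unipotent invariant measures lying over the Burger-Roblin measure. They apply Ratner's theorem in the fibers, and then show that the algebraic data so obtained cannot vary equivariantly, because the base recurs along a set of times which is too spread out. We replace the Burger-Roblin measure by the space of digit sequences, on which the finite permutations of digits act. This is our main new device. It allows us to shear two points of {\it different} fibers by exactly the same time, and this rules out the analogue of the graph measures which occur in \cite{MO1}.

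Shearing by polynomial divergence is due to Ratner \cite{Ra1}, and was carried out along fractal sets of return times in \cite{Li,MO2}. The use of martingales in such an argument is borrowed from Benoist and Quint \cite{BQ1}, and conditioning a self-similar measure on the letter counts of its words appears in \cite{GSSY}. Section \ref{sec:lin} adapts the linearization method of Dani-Margulis \cite{DM} and Mozes-Shah \cite{MS}.

\section{Permutations of digits and recurrence}\label{sec:rec}

Fix $\nu$ as in \eqref{ss}, and a compact interval $I\ni0$ with $f_a(I)\subset I$ for all $a$. Any sufficiently large interval centered at $0$ will do. Let $B=\cA^\N$ and $\beta=p^{\otimes\N}$. For a word $w=w_1\cdots w_m$, we write $f_w=f_{w_1}\circ\cdots\circ f_{w_m}$ and $I_w=f_w(I)$, and $[w]\subset B$ is the cylinder of sequences beginning with $w$. Then $\nu=\pi_*\beta$, where $\pi(\omega)=\lim_m f_{\omega_1\cdots\omega_m}(0)$.

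We will also read sequences in the opposite direction, from small scales to large ones. For $b\in B$ set
$$R_k(b)=(r_{b_1}\cdots r_{b_k})^{-1},\qquad S_k(b)=R_k(b)f_{b_k\cdots b_1}(0)=\sum_{j=1}^kR_j(b)f_{b_j}(0).$$
Let $\Sym$ be the group of finitely supported permutations of $\N$, acting on $B$ by $(\sigma b)_j=b_{\sigma^{-1}(j)}$. The measure $\beta$ is $\Sym$-invariant, and it is ergodic by the Hewitt-Savage zero-one law. For an interval of integers $J=(l,k]$, let $\Sym_J$ be the group of permutations supported in $J$.

If $\sigma\in\Sym_{(0,k]}$, then $R_j(\sigma b)=R_j(b)$ for $j\ge k$. Hence
$$c(\sigma,b):=S_k(\sigma b)-S_k(b)$$
does not depend on the choice of such a $k$, and $c(\sigma\tau,b)=c(\sigma,\tau b)+c(\tau,b)$. For $\sigma\in\Sym_{(l,k]}$ we have
\be\label{coc}
c(\sigma,b)=R_k(b)\big(f_{(\sigma b)_k\cdots(\sigma b)_{l+1}}(0)-f_{b_k\cdots b_{l+1}}(0)\big),
\ee
and in particular $|c(\sigma,b)|\le|I|\,|R_k(b)|$.

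Given a unipotent subgroup $U=\{u_t\}$, we let $\Sym$ act on $Z:=B\times X$ by
\be\label{act}
\sigma(b,x)=(\sigma b,u_{c(\sigma,b)}x).
\ee
If $\mu$ is an invariant probability measure, then averaging over $\Sym_{(l,k]}$ is a conditional expectation, and for fixed $l$ these averages form a reverse martingale in $k$. If $\mu$ is ergodic and $l=0$, they converge almost surely to the integral with respect to $\mu$.

This section is devoted to the following counterpart of \cite[Prop.~2.1]{MO1}.

\begin{prop}\label{borel}
Let $\mu$ be an ergodic $\Sym$-invariant probability measure on $Z$ which projects to $\beta$. Let $U$ act by unipotent matrices on a finite dimensional real vector space $E$. If $F:Z\to\mathbb P(E)$ is a Borel map such that
$$F(\sigma z)=u_{c(\sigma,b)}F(z)\quad\text{for all $\sigma\in\Sym$ and a.e. }z=(b,x),$$
then $F$ is essentially constant, and its value is fixed by $U$.
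\end{prop}

The proof rests on the fact that the times $c(\sigma,b)$ do not concentrate near the zeros of a polynomial. We write $\|P\|_J=\sup_J|P|$, and we will often use that for polynomials of degree at most $d$ and real intervals $J\subset J'$,
\be\label{growth}
\|P\|_{J'}\le C_d\,(|J'|/|J|)^d\,\|P\|_J .
\ee
The first lemma is standard.

\begin{lem}\label{good}
The measure $\nu$ has no atoms. For each $d\ge1$ there are $C,\alpha>0$ such that for all real polynomials $P$ of degree at most $d$, all words $w$ and all $\ep>0$,
$$\beta\{\omega\in[w]:|P(\pi\omega)|<\ep\|P\|_{I_w}\}\le C\ep^\alpha\beta([w]).$$
\end{lem}

\begin{proof}
Let $\chi(\rho)$ be the supremum of the masses of intervals of length $\rho$. Two of the $f_a$ have different fixed points, so there are words $w,w'$ of the same length $m$ with $I_w\cap I_{w'}=\emptyset$. A short interval misses one of $I_w,I_{w'}$. Iterating \eqref{ss} $m$ times, we obtain for small $\rho$
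$$\chi(\rho)\le(1-\min_ap_a^m)\,\chi(\rho/\min_a|r_a|^m).$$
Hence $\chi(\rho)=O(\rho^{\alpha'})$ for some $\alpha'>0$. By Lagrange interpolation, the set $\{t\in I:|P(t)|<\ep\|P\|_I\}$ consists of at most $d+1$ intervals of length $O(\ep^{1/d})$. This proves the claim for the empty word. For general $w$, apply it to $P\circ f_w$.
\end{proof}

For $b\in B$ and $J=(l,k]$, put
$$\eta(b,J)=\frac1{|J|}+\max_{a\in\cA}\Big|\frac{\#\{j\in J:b_j=a\}}{|J|}-p_a\Big| .$$
By the law of large numbers, $\eta(b,(0,k])\to0$ for $\beta$-a.e.\ $b$.

\begin{lem}\label{spread}
For every $d\ge1$ and $\ep>0$ there is $\eta_0>0$ with the following property. If $J=(l,k]$, $\eta(b,J)\le\eta_0$ and $P$ is a real polynomial of degree at most $d$, then the proportion of $\sigma\in\Sym_J$ for which
$$|P(c(\sigma,b))|<\eta_0\max_{|t|\le|R_k(b)|}|P(t)|$$
is at most $\ep$.
\end{lem}

\begin{proof}
Otherwise there is a sequence of counterexamples $(b,J,P)$ with $\eta_0\to0$. We normalize the polynomials $P(R_k(b)\,\cdot)$ to have norm one on $[-1,1]$. Passing to a subsequence, they converge to a polynomial $P_\infty\ne0$, and $f_{b_k\cdots b_{l+1}}(0)$ converges to some $t_\infty\in I$.

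Let $\sigma$ be uniformly distributed in $\Sym_J$. For fixed $m$, the letters $(\sigma b)_k,\dots,(\sigma b)_{k-m+1}$ are a sample without replacement from $(b_j)_{j\in J}$. As $\eta(b,J)\to0$, their joint law tends to $p^{\otimes m}$. These letters determine $f_{(\sigma b)_k\cdots(\sigma b)_{l+1}}(0)$ up to an error $|I|\max_a|r_a|^m$, so the law of this number tends to $\nu$. Now \eqref{coc} gives $\nu\{t:P_\infty(t-t_\infty)=0\}\ge\ep$, which is impossible as $\nu$ has no atoms.
\end{proof}

\noindent{\it Proof of Proposition \ref{borel}.}
Suppose that $\kappa:=\mu(F^{-1}Q)>0$ for a compact set $Q\subset\mathbb P(E)$ containing no $U$-fixed point. For a.e.\ $z=(b,x)$, the proportion of $\sigma\in\Sym_{(0,k]}$ with $u_{c(\sigma,b)}F(z)\in Q$ tends to $\kappa$.

For $0\ne v\in E$, the leading coefficient of the polynomial $t\mapsto u_tv$ is fixed by $U$. So $u_tF(z)$ converges to a $U$-fixed point as $|t|\to\infty$, and $\{t:u_tF(z)\in Q\}$ is bounded. Since $|R_k(b)|\to\infty$, this contradicts Lemma \ref{spread} for $P(t)=t$ and $\ep=\kappa/2$.

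Therefore $F(z)$ is $U$-fixed almost surely. Then $F$ is $\Sym$-invariant, and hence essentially constant. \qed

\section{Invariant measures on the skew product}\label{sec:rig}

We keep the action \eqref{act}, and we let $G$ act on $Z=B\times X$ through the second factor. Our goal here is the following rigidity theorem.

\begin{thm}\label{rigid}
Let $\mu$ be an $\Sym$-invariant probability measure on $Z$ which projects to $\beta$. If $Ux$ is dense in $X$ for $\mu$-a.e.\ $(b,x)$, then $\mu$ is $G^\flat$-invariant.
\end{thm}

As $\beta$ is ergodic, almost all ergodic components of $\mu$ satisfy the same hypotheses. We therefore assume that $\mu$ is ergodic. If $G$ is abelian, then $G^\flat$ is trivial, so we also assume that $G$ is not abelian. It follows that
\be\label{noncentral}
\text{the polynomial $t\mapsto\Ad u_t$ is not constant.}
\ee
Indeed, suppose that $U$ is central. As $U$ has a dense orbit, $U\G$ is then a dense subgroup of $G$ whose commutators lie in $\G$. By continuity and connectedness, all commutators of $G$ are trivial, a contradiction.

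Let $L$ be the centralizer of $U$ in $G$, and $\fl$ its Lie algebra. The actions of $L$ and $\Sym$ on $Z$ commute. The main step is:

\begin{prop}\label{extra}
The measure $\mu$ is invariant under a non-trivial unipotent one-parameter subgroup $V<L$.
\end{prop}

\subsection{Pairs of nearby points}
Call $z=(b,x)$ {\it generic} if $Ux$ is dense and the averages of $\delta_{\sigma z}$ over $\sigma\in\Sym_{(0,k]}$ converge to $\mu$. Almost every point is generic. Since $L$ commutes with $\Sym$,
\be\label{gen}
\text{if $h\in L$ and both $z$ and $hz$ are generic, then $h_*\mu=\mu$.}
\ee

Let $\eta_0$ be given by Lemma \ref{spread} for the degree $2\dim G$ and the proportion $1/4$. Given $\ep>0$, choose a compact set $K$ of generic points with $\mu(K)>1-\ep/8$, and an integer $\ell\ge2$ such that
$$\beta\{b:\eta(b,(0,k])\le\eta_0\text{ for all }k\ge\ell\}>1-\ep/2.$$
For $l\ge0$, let $\Omega_l$ be the set of $z=(b,x)\in K$ such that for every $k\ge l+\ell$,
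\begin{itemize}
\item $\eta(b,(l,k])\le\eta_0$, and
\item $\sigma z\in K$ for at least three quarters of the $\sigma\in\Sym_{(l,k]}$.
\end{itemize}
By the shift invariance of $\beta$, and Doob's maximal inequality for the averages of $1_{Z\setminus K}$ over the groups $\Sym_{(l,k]}$, $k>l$, we have
\be\label{omega}
\mu(\Omega_l)\ge1-\ep\quad\text{for every }l\ge0 .
\ee
For even $i$, let $\tau_i$ be the transposition of $i-1$ and $i$. These transpositions commute with one another.

\begin{lem}\label{pairs}
For a suitable $\ep>0$, there are sequences $z_n=(b^n,x_n)$ and $\tilde z_n=(\tilde b^n,\tilde x_n)$ with
\be\label{disp}
\tilde x_n=\exp(W_n)h_nx_n,\qquad W_n\in\fg\setminus\fl,\quad W_n\to0,\quad h_n\to h\text{ in }L,
\ee
such that one of the following holds for all $n$:
\begin{enumerate}
\item $\tilde b^n=b^n$ and $z_n,\tilde z_n\in\Omega_0$;
\item $\tilde z_n=\tau_{i_n}\tau_{j_n}z_n$ and $z_n,\tilde z_n\in\Omega_0\cap\Omega_{i_n}\cap\Omega_{j_n}$, where $i_n<j_n$ are even and $i_n\to\infty$.
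\end{enumerate}
\end{lem}

\begin{proof}
Disintegrate $\mu=\int\delta_b\otimes\mu_b\,d\beta(b)$. Fix a compact neighborhood $L_0$ of $e$ in $L$, and consider the Borel set
$$Z_0=\{(b,x):\mu_b(L_0x)>0\}.$$

Suppose first that $\mu(Z_0)=0$, and take $\ep=1/2$. For some $b$, the set $Q=\{x:(b,x)\in\Omega_0\setminus Z_0\}$ has positive $\mu_b$-measure. Choose $x\in Q$ in the support of $\mu_b|_Q$. As $\mu_b(L_0x)=0$, there are points $\exp(W_n)x\in Q\setminus L_0x$ with $W_n\to0$. For large $n$ we have $W_n\notin\fl$, and we are in case (1) with $h_n=e$.

Suppose now that $\mu(Z_0)>0$. By the Jankov-von Neumann selection theorem and Lusin's theorem, there are a compact set $B'\subset B$ of positive measure and a continuous map $y:B'\to X$ whose graph lies in $Z_0$. Then
$$A=\{(b,x):b\in B',\ x\in L_0y(b)\}$$
has positive measure. For even $i$, let $E_i\subset Z$ be the event that $f_{b_{i-1}}$ and $f_{b_i}$ do not commute. These events are independent and invariant under all $\tau_j$. They have a common probability, which is positive because commuting contractions have the same fixed point. By independence, $1_{E_i}$ converges weakly in $L^2(\mu)$ to this probability. Hence for some $\kappa>0$ the sets $A_i=\tau_i(A\cap E_i)$ have measure at least $\kappa$ for all large even $i$. We take $\ep=\kappa^2/20$.

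By the Cauchy-Schwarz inequality, among infinitely many sets of measure at least $\kappa$ there are two whose intersection has measure at least $\kappa^2/2$. So for each $n$ there are positive multiples $i=i_n<j=j_n$ of $2n$ with $\mu(A_i\cap A_j)\ge\kappa^2/2>6\ep$. By \eqref{omega}, there is $z\in A_i\cap A_j$ such that $z_n:=\tau_iz$ and $\tilde z_n:=\tau_jz$ belong to $\Omega_0\cap\Omega_i\cap\Omega_j$. These points satisfy (2), and both lie in $A\cap E_j$.

It remains to verify \eqref{disp}. Write $x_n=g_ny(b^n)$ and $\tilde x_n=\tilde g_ny(\tilde b^n)$ with $g_n,\tilde g_n\in L_0$. The sequences $b^n$ and $\tilde b^n$ agree in the first $i_n-2$ places, and $y$ is continuous on the compact set $B'$. Therefore $\tilde x_n=\exp(W_n)h_nx_n$ with $h_n=\tilde g_ng_n^{-1}$ and $W_n\to0$. Passing to a subsequence, $h_n$ converges.

On the other hand, $\tilde x_n=u_{t_n}x_n$ with $t_n=c(\tau_j,\tau_ib^n)+c(\tau_i,b^n)$. Since $z_n\in E_j$, formula \eqref{coc} gives
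$$|t_n|\ge c_0|R_{j}(b^n)|-|I|\,|R_{i}(b^n)|,$$
where $c_0>0$ is the least non-zero value of $|f_{aa'}(0)-f_{a'a}(0)|$. As $j_n-i_n\to\infty$, we get $|t_n|\to\infty$.

Suppose that $W_n\in\fl$. Then $u_{-t_n}\exp(W_n)h_n$ commutes with $U$ and fixes $x_n$. So it fixes every point of $\overline{Ux_n}=X$. The kernel of the action of $G$ on $X$ is discrete and normal, hence central, and thus $\Ad u_{t_n}=\Ad(\exp(W_n)h_n)$. The right hand side is bounded. By \eqref{noncentral} this happens for only finitely many $n$, which we discard.
\end{proof}

\subsection{Proof of Proposition \ref{extra}}
Take the sequences of Lemma \ref{pairs}. In case (1), call the intervals $(0,k]$ with $k\ge\ell$ {\it admissible}. In case (2), call $(l,k]$ admissible for $n$ if
$$l\in\{0,i_n,j_n\},\qquad k\ge l+\ell,\qquad(l,k]\cap\{i_n-1,i_n,j_n-1,j_n\}=\emptyset .$$
Here every integer $k\ge\ell$ outside $[i_n-1,i_n+\ell)\cup[j_n-1,j_n+\ell)$ is the right endpoint of an admissible interval. So in both cases, for large $n$, the right endpoints start at $\ell$ and have gaps at most $2\ell+3$.

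If $J=(l,k]$ is admissible, then $z_n,\tilde z_n\in\Omega_l$, the sequences $b^n$ and $\tilde b^n$ agree on $J$, and $R_k(b^n)=R_k(\tilde b^n)$. By \eqref{coc},
\be\label{same}
c(\sigma,b^n)=c(\sigma,\tilde b^n)\quad\text{for all }\sigma\in\Sym_J .
\ee
Moreover $\sigma\tilde b^n$ equals $\sigma b^n$ in case (1), and $\tau_{i_n}\tau_{j_n}\sigma b^n$ in case (2).

Fix a Euclidean norm on $\fg$ and put
$$Q_n(t)=\Ad(u_t)W_n,\qquad M_n(k)=\max_{|t|\le|R_k(b^n)|}\|Q_n(t)\| .$$
As $W_n\notin\fl$, the polynomial $Q_n$ is not constant, so $M_n(k)$ increases to infinity with $k$. For fixed $k$ we have $M_n(k)\to0$ as $n\to\infty$. By \eqref{growth}, the ratios $M_n(k+1)/M_n(k)$ are uniformly bounded.

Let $\delta>0$. In what follows, implied constants are independent of $n$ and $\delta$. For large $n$, let $J_n$ be an admissible interval whose right endpoint $k_n$ is maximal subject to $M_n(k_n)\le\delta$. As the gaps are bounded,
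$$M_n(k_n)\asymp\delta\quad\text{and}\quad k_n\to\infty .$$
Each of the three conditions
$$\sigma z_n\in K,\qquad\sigma\tilde z_n\in K,\qquad\|Q_n(c(\sigma,b^n))\|^2\ge\eta_0M_n(k_n)^2$$
holds for at least three quarters of the $\sigma\in\Sym_{J_n}$, by the definition of $\Omega_l$ and Lemma \ref{spread}. Let $\sigma_n$ satisfy all three, and put $c_n=c(\sigma_n,b^n)$. By \eqref{disp} and \eqref{same},
$$\sigma_nz_n=(\sigma_nb^n,\,u_{c_n}x_n),\qquad\sigma_n\tilde z_n=\big(\sigma_n\tilde b^n,\,\exp(Q_n(c_n))\,h_nu_{c_n}x_n\big).$$
Since $|c_n|\le|I|\,|R_{k_n}(b^n)|$ and the degree of $Q_n$ is bounded, we have
$$\|Q_n(c_n)\|\asymp\delta\quad\text{and}\quad\|Q_n'(c_n)\|=O\big(\delta/|R_{k_n}(b^n)|\big).$$

Pass to a subsequence along which $\sigma_nz_n\to z\in K$ and $Q_n(c_n)\to W^\delta$. The first coordinates of $\sigma_nz_n$ and $\sigma_n\tilde z_n$ have the same limit, so
$$\sigma_n\tilde z_n\to\exp(W^\delta)hz\in K.$$
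We have $\|W^\delta\|\asymp\delta$. If $\xi$ is the generator of $U$, then $[\xi,Q_n(c_n)]=Q_n'(c_n)\to0$, and so $W^\delta\in\fl$. Furthermore $\ad Q_n(c_n)$ has the same characteristic polynomial as $\ad W_n$, which tends to $0$. Hence $\ad W^\delta$ is nilpotent.

By \eqref{gen}, the element $\exp(W^\delta)h$ belongs to the stabilizer of $\mu$, which is a closed subgroup. The element $h$ does not depend on $\delta$. Letting $\delta\to0$, we see that $h$ stabilizes $\mu$, and hence so does each $\exp(W^\delta)$. Let $W$ be a limit point of $W^\delta/\|W^\delta\|$ as $\delta\to0$. Then $0\ne W\in\fl$, $\ad W$ is nilpotent, and each $\exp(sW)$ is a limit of powers of the $\exp(W^\delta)$. So $V=\exp\R W$ has the required properties. \qed

\subsection{Proof of Theorem \ref{rigid}}
Let $\cH$ be the set of closed connected subgroups $H<G$ such that $H\cap\G$ is a lattice in $H$ and some unipotent one-parameter subgroup of $G$ contained in $H$ acts ergodically on $H/H\cap\G$. The orbits $H\G/\G$ are closed. For $H\in\cH$, fix a non-zero vector $p_H\in\bigwedge^{\dim H}\Lie(H)\subset\bigwedge^{\dim H}\fg$. We recall:

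\begin{thm}[{\cite[Thm.~1.1]{Ra1}, \cite[Thm.~3.4]{DM}; see also \cite[\S\S2--3]{MS}}]\label{dm}
The set $\cH$ is countable. For each $H\in\cH$, the orbit $\G p_H$ has finitely many points in every bounded set.
\end{thm}

We prove Theorem \ref{rigid} by induction on $\dim G$. Let $V=\{v_s\}$ be given by Proposition \ref{extra}. By Ratner's theorem applied to $V$, each orbit $Vx$ is equidistributed with respect to the $F_x$-invariant probability measure $\lambda_x$ on a closed orbit $F_xx$, where $F_x\supset V$ is closed and connected. The map $x\mapsto\lambda_x$ is Borel, being a pointwise limit of continuous maps. As $F_x$ is the identity component of the stabilizer of $\lambda_x$, the map $x\mapsto\Lie(F_x)$ is also Borel. The $V$-invariance of $\mu$ and dominated convergence give
\be\label{lift}
\mu=\int_Z\delta_b\otimes\lambda_x\,d\mu(b,x).
\ee

Since $U$ commutes with $V$, we have $F_{ux}=uF_xu^{-1}$ for $u\in U$. By ergodicity, $\dim F_x$ is almost surely equal to a constant $m\ge1$. We apply Proposition \ref{borel} to the map
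$$(b,x)\mapsto\textstyle\bigwedge^m\Lie(F_x)\in\mathbb P(\bigwedge^m\fg).$$
It shows that $F_x$ is almost surely equal to a fixed subgroup $F$, which is normalized by $U$.

We claim that $F$ is normal in $G$. Choose $x=g\G$ such that $F_x=F$ and $Ux$ is dense. Then $H=g^{-1}Fg$ belongs to $\cH$. The group $U'=g^{-1}Ug$ is unipotent and normalizes $H$, so it fixes $p_H$. The set $U'\G$, and hence $\G U'$, is dense in $G$. Thus $Gp_H$ lies in the closure of $\G p_H$, which is discrete by Theorem \ref{dm}. As $G$ is connected, it fixes $p_H$, proving the claim.

Since $F\G$ is closed, $\bar\G=F\G/F$ is a lattice in $\bar G=G/F$, and the fibers of $X\to\bar X=\bar G/\bar\G$ are the $F$-orbits. The image $\bar\mu$ of $\mu$ in $B\times\bar X$ satisfies the hypotheses of the theorem, so it is $\bar G^\flat$-invariant by induction. By \eqref{lift}, $\mu$ is obtained from $\bar\mu$ by placing the $F$-invariant probability measure on each fiber. This operation commutes with the action of $G$. As the image of $G^\flat$ in $\bar G$ is contained in $\bar G^\flat$, the measure $\mu$ is $G^\flat$-invariant. \qed

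\section{Non-divergence and avoidance of closed orbits}\label{sec:lin}

In this section, $\phi_n$ satisfies the hypotheses of Theorem \ref{main}, and $I$ is chosen large enough to contain all $s_n$.

The curve $s\mapsto\phi_n(t+s/T_n)\phi_n(t)^{-1}$ starts at $e$ and has logarithmic derivative $T_n^{-1}\partial\phi_n(t+s/T_n)$. Hence hypothesis (a) implies that
\be\label{local}
\phi_n(t+s/T_n)\phi_n(t)^{-1}\to\exp(s\xi(t)),
\ee
uniformly for $(s,t)$ in compact sets. The image under $\Ad$ of the left hand side is a polynomial in $s$ of bounded degree, and so the same is true of the limit. Therefore $U^t:=\exp\R\xi(t)$ is unipotent for every $t$.

We now establish the density hypothesis needed for Theorem \ref{rigid}.

\begin{prop}\label{avoid}
The measures $\rho_n=\int\delta_{(t,\phi_n(t)\G)}\,d\nu(t)$ on $I\times X$ form a tight sequence. For any limit $\rho$, the orbit $U^tx$ is dense for $\rho$-a.e.\ $(t,x)$.
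\end{prop}

As $\nu$ need not be doubling, we use cylinders in place of intervals in the usual covering argument.

\begin{lem}\label{cover}
For each $d\ge1$ there are $C,\alpha>0$ with the following property. Let $(P_v)$ be a countable family of non-negative polynomials of degree at most $d$, and suppose that $P_v(s)>1$ for some $s\in I$ and all $v$. For $0<\ep<1$, let $E$ be the set of $t\in I$ for which exactly one index $v$ satisfies $P_v(t)\le1$, and this index satisfies $P_v(t)<\ep$. Then $\nu(E)\le C\ep^\alpha$.
\end{lem}

\begin{proof}
Let $\omega\in\pi^{-1}E$, with index $v$. Let $w$ be the shortest prefix of $\omega$ such that $\|P_v\|_{I_w}\le1$. It exists by continuity, and it is not empty as $P_v(s)>1$. By minimality and \eqref{growth}, we have $\|P_v\|_{I_w}\ge c$ for a constant $c>0$ depending only on $d$ and the $r_a$. Every $\omega'\in[w]\cap\pi^{-1}E$ satisfies $P_v(\pi\omega')\le1$, so its index is also $v$, and $P_v(\pi\omega')<\ep$. Lemma \ref{good} gives
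$$\beta([w]\cap\pi^{-1}E)\le C(\ep/c)^\alpha\beta([w]).$$
The maximal ones among these cylinders are disjoint and cover $\pi^{-1}E$. Summing over them proves the lemma.
\end{proof}

We also need the quantitative non-divergence theorem in the following form. It is the special case of \cite[Thm.~2.2]{Kl} in which the metric space is $B$ with its usual ultrametric. The balls of this space are the cylinders, it has the Besicovitch property, and $\beta$ is doubling.

\begin{thm}[\cite{Kl}]\label{qnd}
Let $C,\alpha>0$ and $0<\varrho\le1$, and let $h:B\to\SL_m(\R)$ be continuous. Suppose that for every primitive subgroup $\Delta<\Z^m$, the covolume $\Phi(\omega)$ of $h(\omega)\Delta$ satisfies $\sup_B\Phi\ge\varrho$ and
$$\beta\{\omega\in[w]:\Phi(\omega)<\ep\sup\nolimits_{[w]}\Phi\}\le C\ep^\alpha\beta([w])\quad\text{for all $w$ and }\ep>0.$$
Then for $\ep\le\varrho$, the set of $\omega$ for which $h(\omega)\Z^m$ has a non-zero vector shorter than $\ep$ has measure at most $C'(\ep/\varrho)^\alpha$, where $C'$ depends only on $C$, $m$ and $\beta$.
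\end{thm}

\noindent{\it Proof of Proposition \ref{avoid}.}
We first prove tightness. Let $\mathfrak r$ be the largest amenable ideal of $\fg$, and let $G'$ be the image of $G$ in ${\rm Aut}(\fg/\mathfrak r)$. The image $\G'$ of $\G$ is a lattice in $G'$, and $X\to G'/\G'$ is proper (see \cite[\S6]{BQ2}). The space $G'/\G'$ is a finite cover of a product of quotients by irreducible lattices. It suffices to prove tightness in each factor. So we may assume that $G$ is semisimple and adjoint without compact factors, and that $\G$ is irreducible and not cocompact.

If the real rank of $G$ is at least two, then $\G$ is arithmetic \cite{Ma}. It preserves a lattice $\fg_\Z\subset\fg$, and $g\G\mapsto\Ad(g)\fg_\Z$ is a proper map to the space of lattices. We apply Theorem \ref{qnd} to $h(\omega)=\Ad\phi_n(\pi\omega)$. Each $\Phi^2$ has the form $P\circ\pi$ for a polynomial $P$ of bounded degree. Lemma \ref{good} gives the second hypothesis, and also $\sup_B\Phi^2\gg\|P\|_I\ge P(s_n)$. The points $\phi_n(s_n)\G$ stay in a compact set, so $P(s_n)$ is bounded below uniformly in $n$ and $\Delta$. Tightness now follows from Mahler's criterion.

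If $G$ has rank one, we use the description of the cusps in \cite{GR}. It provides a countable $\G$-invariant set $\cV=-\cV$ in an exterior power of $\fg$, with a Euclidean norm, such that
\begin{itemize}
\item for each $g\in G$, at most one pair $\pm v\in\cV$ satisfies $\|gv\|\le1$;
\item a subset of $X$ is relatively compact if and only if $g\G\mapsto\inf_{v\in\cV}\|gv\|$ is bounded away from $0$ on it.
\end{itemize}
(The elements of $\cV$ are volume elements of the unipotent radicals attached to the cusps, and the first property expresses the disjointness of horoballs.) Dilating $\cV$, we may assume that $\|\phi_n(s_n)v\|>1$ for all $n$ and $v$. Tightness follows from Lemma \ref{cover} for the polynomials $\|\phi_n(t)v\|^2$, $v\in\cV/\pm$.

We return to a general $G$ and prove the second assertion. Let $H\in\cH$ with $H\ne G$, and put $\cV=\pm\G p_H$. We call the elements of $g\cV/\pm$ the {\it representatives} of $x=g\G$. The representative $v=\pm g\gamma p_H$ satisfies $v\wedge\xi(t)=0$ if and only if $U^t\subset g\gamma H(g\gamma)^{-1}$. In this case $U^tx$ lies in the proper closed submanifold $g\gamma H\G/\G$. In particular,
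\be\label{star}
v\wedge\xi(s_*)\ne0\quad\text{for every representative $v$ of }x_* .
\ee

Let $Y_H$ be the Borel set of $(t,x)\in I\times X$ such that exactly one representative $v$ of $x$ satisfies $v\wedge\xi(t)=0$. We claim that if $U^tx$ is not dense, then $(t,x)\in Y_H$ for some $H\ne G$. By Ratner's theorem, $\overline{U^tx}=gH\G/\G$ with $x=g\G$, $H\in\cH$ and $gp_H\wedge\xi(t)=0$. If also $g\gamma p_H\wedge\xi(t)=0$, then $gH\G/\G\subset g\gamma H\G/\G$. Comparing tangent spaces at $x$, we see that $\gamma p_H$ is a multiple of $p_H$. Theorem \ref{dm} applied to the powers of $\gamma$ forces $\gamma p_H=\pm p_H$, proving the claim.

As $\cH$ is countable, it remains to show that $\rho(Q)=0$ for every compact $Q\subset Y_H$ on which the distinguished representative has norm less than some $M$. For $0<\ep<1$ and $\delta>0$, put
$$N_\delta(t,v)=\ep M^{-2}\|v\|^2+\delta^{-1}\|v\wedge\xi(t)\|^2 .$$
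For $j=1,2$, let $C_j(\delta)$ be the set of $(t,x)\in I\times X$ such that at least $j$ representatives of $x$ satisfy $N_\delta(t,v)\le1$. By Theorem \ref{dm}, these sets are closed. As $\delta\to0$ they decrease, and at a point of their intersection at least $j$ representatives satisfy $v\wedge\xi(t)=0$. By the compactness of $Q$ and \eqref{star}, we may fix $\delta$ such that $Q\cap C_2(\delta)=\emptyset$ and $(s_*,x_*)\notin C_1(\delta)$. Then $(s_n,\phi_n(s_n)\G)\notin C_1(\delta)$ for large $n$.

Let $O$ be the set of $(t,x)\notin C_2(\delta)$ such that $N_\delta(t,v)<\ep$ for some representative $v$ of $x$. It is an open neighborhood of $Q$. We apply Lemma \ref{cover} to the polynomials $N_\delta(t,\phi_n(t)v)$, $v\in\cV/\pm$, whose degrees are bounded independently of $n$, $\ep$ and $\delta$. This gives $\rho_n(O)\le C\ep^\alpha$ for large $n$. Hence $\rho(Q)\le\rho(O)\le C\ep^\alpha$, and we let $\ep\to0$. \qed

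\section{Proof of Theorems \ref{frac}, \ref{digits} and \ref{main}}

\subsection{Proof of Theorem \ref{main}}\label{sec:main}
Tightness is contained in Proposition \ref{avoid}. We may assume $T_n\ge1$. For $\omega\in B$, let $m=m_n(\omega)$ be the largest integer with $T_n|r_{\omega_1}\cdots r_{\omega_m}|\ge1$. It tends to infinity with $n$, uniformly in $\omega$. Fix a letter $a_0$ and set
\begin{gather*}
t=\pi(\omega),\qquad t'=\pi(\omega_{m+1},\omega_{m+2},\dots),\qquad\lambda=T_nr_{\omega_1}\cdots r_{\omega_m},\\
b=(\omega_m,\dots,\omega_1,a_0,a_0,\dots),\qquad x=\phi_n(t)\G .
\end{gather*}
The parameter $\theta=(t,t',\lambda)$ ranges over a fixed compact set $\Theta$ on which $|\lambda|\ge1$, and
\be\label{time}
T_nt=\lambda\,(S_m(b)+t').
\ee
Let $\tilde\mu_n$ be the law of $(\theta,b,x)$ when $\omega$ has law $\beta$. These measures on $\Theta\times B\times X$ are tight. We will prove the stronger statement that
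\be\label{strong}
\text{every limit $\tilde\mu$ of $(\tilde\mu_n)$ is invariant under $G^\flat$, acting on $X$.}
\ee

Rearranging the letters $\omega_1,\dots,\omega_m$ while keeping the others in place changes none of $m$, $\lambda$ and $t'$, nor the measure of the cylinder $[\omega_1\cdots\omega_{m+1}]$. This has two consequences.

First, given $m$ and the number of occurrences of each letter in $\omega_1\cdots\omega_m$, all arrangements of these letters are equally likely. Their frequencies tend to $p$ almost surely. Hence the projection of $\tilde\mu$ to $B$ is $\beta$.

Second, fix $\sigma\in\Sym$. For large $n$, the rearrangement which replaces $b$ by $\sigma b$ is a measure preserving bijection of $(B,\beta)$. By \eqref{time}, it replaces $t$ by $t+\lambda c(\sigma,b)/T_n$. The function $c(\sigma,\cdot)$ is continuous, as it depends on finitely many coordinates. So \eqref{local} shows that $\tilde\mu$ is invariant under
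$$(\theta,b,x)\mapsto\big(\theta,\ \sigma b,\ \exp(c(\sigma,b)\lambda\xi(t))\,x\big).$$

Disintegrate $\tilde\mu$ over $\Theta$. For a.e.\ $\theta$, the conditional measure $\mu_\theta$ on $B\times X$ is invariant under the action \eqref{act} defined by the unipotent flow $u_s=\exp(s\lambda\xi(t))$. The projections of the $\mu_\theta$ to $B$ are $\Sym$-invariant and average to the ergodic measure $\beta$, so almost all of them equal $\beta$. By Proposition \ref{avoid}, for a.e.\ $\theta$ the orbit $U^tx$ is dense for $\mu_\theta$-a.e.\ $(b,x)$. Theorem \ref{rigid} now shows that almost every $\mu_\theta$ is $G^\flat$-invariant. This proves \eqref{strong}. \qed

\subsection{Proof of Theorem \ref{frac}}
Replacing $X$ by $\overline{Ux}=Hx$ and $G$ by $H$, we may assume that $x=e\G$ and that $Ux$ is dense. Each fiber of $X\to\T(X)$ is a $G^\flat$-orbit, and carries at most one $G^\flat$-invariant probability measure. Therefore
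\be\label{det}
\begin{gathered}
\text{a $G^\flat$-invariant probability measure on $X$}\\
\text{is determined by its projection to }\T(X).
\end{gathered}
\ee
Given $T_n\to\infty$, apply Theorem \ref{main} with $\phi_n(t)=u_{T_nt}$ and $s_n=0$. Together with \eqref{det}, it gives the last assertion of Theorem \ref{frac}.

If $\chi$ is a non-trivial character of $\T(X)$, then $\chi(u_tx)=e^{2\pi i\alpha t}$, where $\alpha\ne0$ as $Ux$ is dense. So $\int\chi(u_{Tt}x)\,d\nu(t)$ tends to $0$ as $T\to\infty$ if and only if the Fourier transform of $\nu$ vanishes at infinity. The first assertion follows. \qed

\subsection{Proof of Theorem \ref{digits}}
Again we assume that $x=e\G$ and that $Ux$ is dense. Put $\cK_n=\{\sum_{j<n}d_jq^j:d_j\in D\}$. For an integer $A\ge1$, let $\zeta_{A,n}$ be the average of $\delta_{u_lx}$ over the block $l\in Aq^n+\cK_n$.

We apply subsection \ref{sec:main} with $\cA=D$, $f_a(t)=(t+a)/q$, $p_a=1/|D|$ and
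$$\phi_n(t)=u_{q^n(t+A)},\qquad T_n=q^n,\qquad s_n=-A.$$
Here $m=n$ and $\lambda=1$, and $\zeta_{A,n}$ is the image of $\tilde\mu_n$ under the continuous map $(\theta,b,y)\mapsto u_{-t'}y$. As $G^\flat$ is normal, \eqref{strong} shows that for fixed $A$ the sequence $\zeta_{A,n}$ is tight and its limits are $G^\flat$-invariant.

Let $\zeta_N$ be the average of $\delta_{u_lx}$ over $l\in\cK(N)$. Fix $j\ge3$, and suppose that $N$ has $n+j$ digits. The set $\cK(N)$ is the union of some complete blocks $Aq^n+\cK_n$ with $A<q^j$, of at most one incomplete block, and of at most $2|D|^n$ integers below $q^n$. Counting the elements with $n+j-1$ digits gives $|\cK(N)|\ge|D|^{n+j-2}$. Hence
\be\label{blocks}
\zeta_N=\sum_{A<q^j}c_{A,N}\,\zeta_{A,n}+O(|D|^{2-j})
\ee
in total variation, for some probability vector $(c_{A,N})_A$. Letting $N\to\infty$ and then $j\to\infty$, we conclude that $(\zeta_N)$ is tight and that its limits are $G^\flat$-invariant.

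This applies in particular to the full set of digits, so $m_Y$ is $G^\flat$-invariant. Thus $Y$ is the preimage of the closed subgroup $\bar Y<\T(X)$ generated by the image $\bar u$ of $u_1$, and $m_Y$ projects to the Haar measure of $\bar Y$. Since $X\to\T(X)$ is open with connected fibers, $\bar Y$ has $k$ components. By \eqref{det}, $\zeta_N\to m_Y$ if and only if
\be\label{weyl}
\frac1{|\cK(N)|}\sum_{l\in\cK(N)}e^{2\pi i\alpha l}\to0
\ee
whenever $e^{2\pi i\alpha}$ is the value at $\bar u$ of a non-trivial character of $\bar Y$.

Suppose that $\alpha$ is irrational. The average of $e^{2\pi i\alpha l}$ over a block has modulus
$$\prod_{m<n}\Big|\frac1{|D|}\sum_{a\in D}e^{2\pi i\alpha aq^m}\Big| .$$
For distinct $a,a'\in D$, the sequence $\alpha(a-a')q^m$ never equals $0$ in $\R/\Z$. It does not converge to $0$ either, since $0$ is a repelling fixed point of multiplication by $q$. So infinitely many factors are bounded away from $1$, and the product tends to $0$. The decomposition used for \eqref{blocks} then gives \eqref{weyl}.

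The characters with rational $\alpha$ are those of finite order, that is, the characters of the group of components of $\bar Y$. This group is cyclic of order $k$ and generated by $\bar u$. So they correspond to $\alpha=1/k,\dots,(k-1)/k$. For these values, \eqref{weyl} says exactly that $\cK$ is equidistributed modulo $k$. \qed

\subsection{Proof of Corollary \ref{transfer}}
Put $T_n=\max_{t\in[0,1]}\|\partial\phi_n(t)\|$. If $T_n$ were bounded along a subsequence, then for a short interval $J$ the sets $\phi_n(J)\G$ would have uniformly small diameter along it, contrary to the hypothesis. So $T_n\to\infty$.

It suffices to prove convergence along a further subsequence of any given subsequence. We may therefore assume that $T_n^{-1}\partial\phi_n$ converges to a polynomial $\xi\ne0$. Choose $s_*\in(0,1)$ with $\xi(s_*)\ne0$. By \eqref{local}, which uses only hypothesis (a), the group $\exp\R\xi(s_*)$ is unipotent. It is ergodic by Moore's theorem, so the orbit of some point $x_*$ is dense. Applying the hypothesis to intervals shrinking to $s_*$, we find $s_n\to s_*$ with $\phi_n(s_n)\G\to x_*$. Since $G^\flat=G$, Theorem \ref{main} completes the proof. \qed

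\end{document}
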